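\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\w}{\omega}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\Wall}{\mathsf W}
\newcommand{\cc}{\mathfrak c}

\begin{document}

\title[Embedding large spaces into first-countable Lindel\"of spaces]{Embedding large spaces into\\ first-countable Lindel\"of $T_1$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Arhangel'skii asked whether every first-countable Lindel\"of $T_1$-space has cardinality at most $\cc$. We answer this question in the negative by constructing in ZFC such a space of cardinality $2^{\cc}$. The space consists of countably many layers built over the Wallman extension of $\w$. Iterating the construction, we show that every metrizable space of cardinality below the first inaccessible cardinal embeds into a first-countable Lindel\"of $T_1$-space.
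\end{abstract}

\maketitle

\section{Introduction}

By the celebrated theorem of Arhangel'skii \cite{Arh}, a first-countable Lindel\"of Hausdorff space has at most $\cc=2^{\aleph_0}$ points. The history of this theorem and its many generalizations are surveyed in \cite{Hod}. Gryzlov \cite{Gry} proved that for compact spaces the Hausdorff axiom is not needed: a compact $T_1$-space whose points are $G_\delta$-sets has cardinality at most $\cc$. The subject of this paper is the corresponding problem for Lindel\"of spaces, which is due to Arhangel'skii; see \cite[Problem 4.12]{Tall}.

\begin{problem}\label{prob}
Does every first-countable Lindel\"of $T_1$-space have cardinality at most $\cc$?
\end{problem}

Arhangel'skii showed that a Lindel\"of $T_1$-space with points $G_\delta$ is smaller than the first measurable cardinal, and Juh\'asz constructed arbitrarily large spaces of this kind below that cardinal; see \cite{Juh} and the introduction of \cite{BS}. Consistent regular examples of cardinality $>\cc$ were given in \cite{Sh}, \cite{Dow}, \cite{Us}. None of these constructions yields a large first-countable space. Just \cite{Just} proved that Gryzlov's bound fails for subspaces which are only relatively compact in a $T_1$-space. To our knowledge, no counterexample to Problem~\ref{prob} was known, even under additional set-theoretic assumptions.

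In Theorem~\ref{t:main} we shall prove in ZFC that for every ordinal $\alpha\ge1$ below the first inaccessible cardinal there is a first-countable Lindel\"of $T_1$-space of cardinality $\beth_\alpha$. The case $\alpha=2$ solves Problem~\ref{prob} and shows that the inequality $|X|\le 2^{\chi(X)L(X)}$ fails for $T_1$-spaces. If there are no inaccessible cardinals, then the sizes of first-countable Lindel\"of $T_1$-spaces have no upper bound at all. In Theorem~\ref{t:emb} we shall deduce an embedding theorem for metrizable spaces. The compactness property behind these results is introduced in Section~\ref{s:lay}, and the main construction occupies Section~\ref{s:W}. In Section~\ref{s:ex} we describe the simplest counterexample and show that some very small first-countable spaces admit no embedding of the above type.

Our construction resembles that of Banakh, Bardyla and Ravsky \cite{BBR}. They take limit points from the Wallman extension and keep only a union of compact pieces of it, thus trading compactness for better separation. We also take limit points from a Wallman extension and form a union of compact-like pieces, but what we gain in the trade is countable character. Three known ideas are involved. The use of $\w$ layers, each supplying limits for the previous one, goes back to the example of Juh\'asz \cite{Juh}. Punctured neighborhoods are used as in the Alexandroff duplicate. Replacing the points of a space by fibers, in the manner of Fedorchuk's resolutions, was applied to large Lindel\"of spaces by Dow \cite{Dow} and Usuba \cite{Us}. The new ingredient is the system of neighborhoods in Section~\ref{s:W}, which allows the layers to be stacked without losing the first axiom of countability or the axiom $T_1$.

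\section{Layered spaces}\label{s:lay}

No separation axioms are included in the definitions of compact and Lindel\"of spaces. An ultrafilter $\U$ on a topological space {\em converges} to a point if it contains all neighborhoods of this point, and $\U$ is {\em free} if it contains no singleton. For a map $f$ defined on a member of $\U$, by $f(\U)$ we denote the ultrafilter $\{B:f^{-1}(B)\in\U\}$ on the target of $f$.

A topological space $X$ is called
\begin{itemize}
\item {\em layered} if it is equipped with an increasing sequence of subsets $(X_n)_{n\in\w}$ such that $X=\bigcup_{n\in\w}X_n$ and every ultrafilter on $X$ containing $X_n$ converges to some point of $X_{n+1}$;
\item {\em admissible} if it is a layered first-countable $T_1$-space.
\end{itemize}
The layers of a layered space are always denoted by subscripts. A compact space $X$ is layered by the sets $X_n=X$.

\begin{proposition}\label{p:L}
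Each layered space $X$ is Lindel\"of. Moreover, $X\times L$ is Lindel\"of for every Lindel\"of space $L$.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be an open cover of $X$ and $n\in\w$. If no finite subfamily of $\mathcal V$ covers $X_n$, then some ultrafilter contains $X_n$ and all the sets $X\setminus V$, $V\in\mathcal V$. Such an ultrafilter has no limit point, which is impossible. So each layer is covered by finitely many members of $\mathcal V$, and $X$ is Lindel\"of.

Now let $\mathcal V$ be a cover of $X\times L$ by open rectangles and $n\in\w$. By the preceding paragraph, for every $y\in L$ the set $X_n\times\{y\}$ is covered by finitely many members of $\mathcal V$ that meet $X\times\{y\}$. They cover $X_n\times O_y$ for some neighborhood $O_y$ of $y$. As $L$ is Lindel\"of, $X_n\times L$ is covered by countably many members of $\mathcal V$. Hence so is $X\times L$.
\end{proof}

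At each point $z$ of an admissible space $Z$ we fix a decreasing neighborhood base $(B_k(z))_{k\in\w}$ consisting of open sets, and put $B_k^*(z)=B_k(z)\setminus\{z\}$. The following properties are immediate from the axiom $T_1$ and the definitions.
\begin{itemize}
\item[(B1)] $\bigcap_{k\in\w}B_k(z)=\{z\}$ and $\bigcap_{k\in\w}B^*_k(z)=\emptyset$.
\item[(B2)] If $z'\in B_k(z)$, then for all sufficiently large $m$ we have $B_m(z')\subset B_k(z)$ and $B^*_m(z')\subset B^*_k(z)$, and also $z\notin B_m(z')$ unless $z'=z$.
\item[(B3)] A free ultrafilter converging to $z$ contains $B_k^*(z)$ for every $k\in\w$.
\end{itemize}

\begin{proposition}\label{p:sum}
Let $Z$ be an admissible space, $I\subset Z_0$, and let $Y^i$, $i\in I$, be admissible spaces. Then the disjoint union $X=Z\cup\bigcup_{i\in I}Y^i$ carries a topology in which it is an admissible space with the layers $X_n=Z_n\cup\bigcup_{i\in I}Y^i_n$.
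\end{proposition}

\begin{proof}
Let each $Y^i$ be an open subspace of $X$, and let the basic neighborhoods of a point $z\in Z$ be the sets
$$V_k(z)=B_k(z)\cup\bigcup\{Y^i:i\in I\cap B_k^*(z)\},\quad k\in\w.$$
By (B2), for any $z'\in B_k(z)$ there is $m$ with $V_m(z')\subset V_k(z)$. So we obtain a first-countable topology, which satisfies the axiom $T_1$ by (B1).

Let $\U$ be an ultrafilter containing $X_n$. If $Z_n\in\U$, then there is $z\in Z_{n+1}$ such that $\U$ contains all the sets $B_k(z)$, so $\U$ converges to $z$. If $Y_n^i\in\U$ for some $i$, then $\U$ converges to a point of $Y^i_{n+1}$. In the remaining case consider the map $\pi:\bigcup_{i\in I}Y^i\to Z$ sending $Y^i$ to $i$. The ultrafilter $\pi(\U)$ is free and contains $Z_0$, so it converges to some $z\in Z_1$. By (B3), $\U$ contains the sets $\pi^{-1}(B^*_k(z))\subset V_k(z)$ and hence converges to $z\in X_{n+1}$.
\end{proof}

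Recall that the {\em hedgehog} $J(D)$ over a set $D$ is the set $\{o\}\cup((0,1]\times D)$ with the following metric. The distance from $o$ to $(a,d)$ is $a$, and the distance from $(a,d)$ to $(a',d')$ is $|a-a'|$ if $d=d'$ and $a+a'$ otherwise. By Kowalsky's theorem \cite[4.4.9]{Eng}, for infinite $D$ every metrizable space of weight $\le|D|$ embeds into $J(D)^\w$.

\begin{proposition}\label{p:metr}
Let $Z$ be an admissible space and $D\subset Z_0$ an infinite discrete subspace. Then there is an admissible space $X$ such that every metrizable space of weight $\le|D|$ embeds into $X_0$.
\end{proposition}

\begin{proof}
Let $Y=\{o\}\cup((0,1]\times Z)$, where the product $(0,1]\times Z$ is an open subspace and the sets $\{o\}\cup((0,2^{-k})\times Z)$ form a neighborhood base at $o$. This is a first-countable $T_1$-space. Put $Y_n=\{o\}\cup((0,1]\times Z_n)$ and observe that $Y_0$ contains $J(D)$ as a subspace.

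Define $h:Y\to[0,1]$ by $h(o)=0$ and $h(a,z)=a$. Given an ultrafilter $\U\ni Y_n$, let $a$ be the limit of $h(\U)$. If $a=0$, then $\U$ converges to $o$. Otherwise $\U$ contains $(0,1]\times Z_n$, its projection to $Z$ converges to some $z\in Z_{n+1}$, and $\U$ converges to $(a,z)$. Thus $Y$ is admissible.

Finally, consider the subspace $X=\bigcup_{n\in\w}(Y_n)^\w$ of the first-countable $T_1$-space $Y^\w$. Taking limits coordinatewise, we see that $X$ is layered by the sets $X_n=(Y_n)^\w$. Since $J(D)^\w\subset X_0$, it remains to apply Kowalsky's theorem.
\end{proof}

The next proposition is a special case of the bound of Arhangel'skii mentioned in the introduction.

\begin{proposition}\label{p:meas}
A first-countable Lindel\"of $T_1$-space $X$ is smaller than every measurable cardinal.
\end{proposition}

\begin{proof}
Otherwise $X$ carries a free ultrafilter $\U$ closed under countable intersections. By the Lindel\"of property, the closures of the members of $\U$ have a common point $x$. Then $\U$ contains all neighborhoods of $x$, and hence contains the $G_\delta$-set $\{x\}$, a contradiction.
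\end{proof}

\section{The layered Wallman extension}\label{s:W}

Let $\A$ be a Boolean algebra of subsets of a nonempty set $D$. The {\em Wallman extension} $\Wall\A$ of $D$ with respect to $\A$ is the set of all ultrafilters in $\A$, with the topology generated by the clopen sets $\langle A\rangle=\{p\in\Wall\A:A\in p\}$, $A\in\A$. In other words, it is the Stone space of $\A$, and so it is compact. For $\A=\mathcal P(D)$ we get the usual Wallman extension of the discrete space $D$, see \cite[\S3.6]{Eng}.

Up to Proposition~\ref{p:lay}, fix such an algebra $\A$, an admissible space $Z$, an injective map $e:\A\to Z_0$, and a well-order $\prec$ on $\A$. For distinct $p,q\in\Wall\A$ put
$$\Delta(p,q)=e(A),\mbox{ where $A$ is the $\prec$-least set belonging to exactly one of $p$, $q$.}$$

\begin{lemma}\label{l:D}
Let $p,q,r\in\Wall\A$.
\begin{itemize}
\item[1)] If $p\ne q$, $q\ne r$ and $\Delta(p,q)\ne\Delta(q,r)$, then $p\ne r$ and $\Delta(p,r)\in\{\Delta(p,q),\Delta(q,r)\}$.
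\item[2)] For every $z\in Z$ the set $\{p\}\cup\{p'\ne p:\Delta(p,p')\ne z\}$ is a neighborhood of $p$ in $\Wall\A$.
\end{itemize}
\end{lemma}

\begin{proof}
1. Let $A$ be the $\prec$-smaller of the two distinct sets that define $\Delta(p,q)$ and $\Delta(q,r)$. The ultrafilters $p,q,r$ agree on all predecessors of $A$, and exactly one of the pairs $p,q$ and $q,r$ disagrees on $A$. Hence $p$ and $r$ disagree on $A$, and $\Delta(p,r)=e(A)$.

2. If $z\notin e(\A)$, then the set is all of $\Wall\A$. If $z=e(A)$, then it contains whichever of $\langle A\rangle$, $\langle D\setminus A\rangle$ contains $p$.
\end{proof}

By $Z^{<\w}$ we denote the set of finite sequences $s=(s_0,\dots,s_{n-1})$ of points of $Z$, including the empty one, and by $|s|=n$ the length of $s$. For $s,t\in Z^{<\w}$ let $\ell(s,t)$ be the length of their longest common initial segment. We write $t\sqsubset s$ if $t$ is a {\em proper} initial segment of $s$. For $k,j\in\w$ put
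$$C_k(s,j)=\bigcup_{j\le i<|s|}B_k^*(s_i).$$
This set decreases as $k$ or $j$ increases, and it is empty for $j\ge|s|$.

Consider the set
$$X=\Wall\A\times Z^{<\w}.$$
For $(p,s)\in X$ and $k\in\w$ let $U_k(p,s)$ be the set of all $(q,t)\in X$ satisfying the following two conditions:
\begin{itemize}
\item[(U1)] $|t|\le|s|$ and $t_i\in B_k(s_i)$ for all $i<|t|$;
\item[(U2)] either $q=p$ and $t\not\sqsubset s$, or $q\ne p$ and $\Delta(p,q)\in C_k(s,\ell(s,t))$.
\end{itemize}
Clearly, $(p,s)\in U_{k+1}(p,s)\subset U_k(p,s)$.

Informally, a point $(p,s)$ records the limit of an ultrafilter in the product $\Wall\A\times Z^{|s|}$. No countable family of product neighborhoods need separate $p$ from all other points $q$. So we append to $s$ the limit $z$ of the values $\Delta(p,q)$, and use the punctured neighborhoods of $z$ for this purpose.

\begin{lemma}\label{l:open}
If $(q,t)\in U_k(p,s)$, then $U_m(q,t)\subset U_k(p,s)$ for some $m\in\w$.
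\end{lemma}

\begin{proof}
By (U1), (B1) and (B2), there is $m$ such that for every $i<|t|$:
\begin{itemize}
\item[(a)] $B_m(t_i)\subset B_k(s_i)$ and $B_m^*(t_i)\subset B_k^*(s_i)$;
\item[(b)] if $t_i\ne s_i$, then $s_i\notin B_m(t_i)$;
\item[(c)] if $q\ne p$, then $\Delta(p,q)\notin B_m^*(t_i)$.
\end{itemize}
Take any $(r,v)\in U_m(q,t)$. Then $|v|\le|t|\le|s|$, and $v_i\in B_m(t_i)\subset B_k(s_i)$ for all $i<|v|$. So $(r,v)$ satisfies condition (U1) in the definition of $U_k(p,s)$.

Put $j=\ell(s,v)$. For $i<j$ we have $s_i=v_i\in B_m(t_i)$, and hence $t_i=s_i$ by (b). So the first $j$ terms of $s$, $t$ and $v$ coincide, which gives $j\le\ell(s,t)$ and $j\le\ell(t,v)$. Together with (a), this implies
\begin{equation}\label{eq}
C_k(s,\ell(s,t))\cup C_m(t,\ell(t,v))\subset C_k(s,j).
\end{equation}
To verify (U2) for $(r,v)$, consider four cases.
\smallskip

1. Let $q=p$ and $r=q$. We know that $t\not\sqsubset s$ and $v\not\sqsubset t$, and have to check that $v\not\sqsubset s$. If $v\sqsubset s$, then $|v|=j$, so $v$ is an initial segment of $t$. It is not a proper one, so $t=v\sqsubset s$, a contradiction.
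\smallskip

2. Let $q\ne p$ and $r=q$. Then $r\ne p$ and $\Delta(p,r)=\Delta(p,q)\in C_k(s,\ell(s,t))\subset C_k(s,j)$.
\smallskip

3. Let $q=p$ and $r\ne q$. Then $r\ne p$ and $\Delta(p,r)=\Delta(q,r)\in C_m(t,\ell(t,v))\subset C_k(s,j)$.
\smallskip

4. Let $q\ne p$ and $r\ne q$. By (\ref{eq}), both $\Delta(p,q)$ and $\Delta(q,r)$ belong to $C_k(s,j)$. Since $\Delta(q,r)\in B_m^*(t_i)$ for some $i<|t|$, condition (c) shows that these two points are distinct. By Lemma~\ref{l:D}(1), $r\ne p$ and $\Delta(p,r)\in C_k(s,j)$.
\end{proof}

By Lemma~\ref{l:open}, the sets $U_k(p,s)$ form a base of a topology on $X$, and $\{U_k(p,s)\}_{k\in\w}$ is a neighborhood base at $(p,s)$. We endow $X$ with this topology and the subsets
$$X_n=\Wall\A\times\bigcup_{j\le n}(Z_n)^j,\quad n\in\w,$$
and call it the {\em layered Wallman extension} of $D$ determined by $\A$ and $Z$.

\begin{proposition}\label{p:T1}
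The space $X$ is a first-countable $T_1$-space. Its subset $X_0=\Wall\A\times\{\emptyset\}$ consists of isolated points.
\end{proposition}

\begin{proof}
We have already seen that $X$ is first-countable. Assume that $(q,t)\in\bigcap_{k\in\w}U_k(p,s)$. By (U1) and (B1), $t$ is an initial segment of $s$. Since $s$ is finite, (B1) also gives $\bigcap_{k\in\w}C_k(s,|t|)=\emptyset$. Therefore (U2) forces $q=p$ and $t\not\sqsubset s$, that is, $(q,t)=(p,s)$. So $X$ is a $T_1$-space. Finally, $U_k(p,\emptyset)=\{(p,\emptyset)\}$ because $C_k(\emptyset,0)$ is empty.
\end{proof}

\begin{proposition}\label{p:lay}
The space $X$ is layered by the sets $X_n$, and hence is admissible.
\end{proposition}

\begin{proof}
The sets $X_n$ increase and cover $X$, since the sets $Z_n$ increase and cover $Z$. Let $\U$ be an ultrafilter on $X$ containing $X_n$. Then $\Wall\A\times(Z_n)^j\in\U$ for some $j\le n$. By the compactness of $\Wall\A$, the image of $\U$ under the map $(q,t)\mapsto q$ converges in $\Wall\A$ to some point $p$. For every $i<j$ the image of $\U$ under the map $(q,t)\mapsto t_i$ contains $Z_n$, and so converges to some $s_i\in Z_{n+1}$. Put $s=(s_0,\dots,s_{j-1})$. For every $k\in\w$ the set
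$$T_k=\{(q,t)\in X:|t|=j\mbox{ and }t_i\in B_k(s_i)\mbox{ for all }i<j\}$$
belongs to $\U$. Let $P=\{p\}\times Z^{<\w}$.

Assume first that $P\in\U$. A sequence of length $j$ is not a proper initial segment of $s$, so $T_k\cap P\subset U_k(p,s)$ for all $k$. Hence $\U$ converges to the point $(p,s)\in X_{n+1}$.

Now assume that $X\setminus P\in\U$, and define $\delta:X\setminus P\to Z$ by $\delta(q,t)=\Delta(p,q)$. The ultrafilter $\delta(\U)$ contains $Z_0$, and it is free by Lemma~\ref{l:D}(2) and the choice of $p$. So it converges to some $z\in Z_1$, and by (B3) we have $\delta^{-1}(B_k^*(z))\in\U$ for all $k$. Put $s'=(s_0,\dots,s_{j-1},z)$. For every $t$ of length $j$ we have $\ell(s',t)\le j$, and therefore $B^*_k(z)\subset C_k(s',\ell(s',t))$. It follows that
$$T_k\cap\delta^{-1}(B_k^*(z))\subset U_k(p,s')\quad\mbox{for all }k\in\w.$$
Thus $\U$ converges to $(p,s')$. This point lies in $X_{n+1}$, because $j+1\le n+1$ and $Z_1\subset Z_{n+1}$.
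\end{proof}

An ordinal $\alpha$ will be called {\em accessible} if there is no strongly inaccessible cardinal $\le\alpha$. As usual, $\beth_0=\aleph_0$, $\beth_{\alpha+1}=2^{\beth_\alpha}$, and $\beth_\alpha=\sup_{\beta<\alpha}\beth_\beta$ for limit $\alpha$. We now come to the two main theorems. The first of them solves Problem~\ref{prob}.

\begin{theorem}\label{t:main}
For every accessible ordinal $\alpha\ge1$ there is a first-countable Lindel\"of $T_1$-space $X$ of cardinality $\beth_\alpha$. Moreover, $X$ can be chosen to be admissible with $|X_0|=\beth_\alpha$, and with $X_0$ discrete if $\alpha$ is a successor ordinal greater than $1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:L}, it suffices to construct the admissible spaces. We proceed by induction on $\alpha$. For $\alpha=1$ take the Cantor set.

Let $\alpha=\beta+1$ with $\beta\ge1$. Put $\lambda=\beth_\beta$, and let $Z$ be an admissible space with $|Z|=|Z_0|=\lambda$. The algebra $\A$ of clopen subsets of the Cantor cube $\{0,1\}^\lambda$ has cardinality $\lambda$, so there is an injective map $e:\A\to Z_0$. The space $\Wall\A$ is homeomorphic to this cube. By Propositions~\ref{p:T1} and \ref{p:lay}, the layered Wallman extension $X=\Wall\A\times Z^{<\w}$ is admissible, $X_0$ is discrete, and $|X|=|X_0|=2^\lambda=\beth_\alpha$.

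Let $\alpha$ be a limit ordinal. Then $\mathrm{cf}(\alpha)\le\alpha\le\beth_\alpha$. If $\mathrm{cf}(\alpha)=\beth_\alpha$, then $\alpha$ is an uncountable regular strong limit cardinal, contrary to the accessibility of $\alpha$. So $\mathrm{cf}(\alpha)\le\beth_\beta$ for some $\beta$ with $1\le\beta<\alpha$. Take an admissible space $Z$ with $|Z|=|Z_0|=\beth_\beta$, a set $I\subset Z_0$ of cardinality $\mathrm{cf}(\alpha)$, and a cofinal family $\{\alpha_i\}_{i\in I}$ of nonzero ordinals in $\alpha$. For $i\in I$ let $Y^i$ be an admissible space with $|Y^i|=|Y_0^i|=\beth_{\alpha_i}$. Proposition~\ref{p:sum} yields an admissible space $X$ with
$$|X|=|X_0|=\beth_\beta+\sum_{i\in I}\beth_{\alpha_i}=\beth_\alpha.\qedhere$$
\end{proof}

\begin{theorem}\label{t:emb}
For a topological space $M$ consider the conditions:
\begin{enumerate}
\item $M$ is metrizable and the cardinal $|M|$ is accessible;
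\item $M$ embeds into the layer $X_0$ of some admissible space $X$;
\item $M$ embeds into a first-countable Lindel\"of $T_1$-space;
\item $M$ is a first-countable $T_1$-space, smaller than every measurable cardinal.
\end{enumerate}
Then $(1)\Ra(2)\Ra(3)\Ra(4)$. In particular, if there are no inaccessible cardinals, then every metrizable space embeds into a first-countable Lindel\"of $T_1$-space.
\end{theorem}

\begin{proof}
Assume (1) and put $\kappa=\max\{|M|,\aleph_0\}$. Then $M$ has weight $\le\kappa$, and the ordinal $\kappa+1$ is accessible. By Theorem~\ref{t:main}, there is an admissible space $Z$ whose layer $Z_0$ is discrete and has cardinality $\beth_{\kappa+1}\ge\kappa$. Now (2) follows from Proposition~\ref{p:metr}. The implications $(2)\Ra(3)$ and $(3)\Ra(4)$ follow from Propositions~\ref{p:L} and \ref{p:meas}, respectively.
\end{proof}

\section{Some examples}\label{s:ex}

The simplest counterexample to Problem~\ref{prob} needs no induction, because the algebra $\mathcal P(\w)$ is itself a compact metrizable space. Let $\A=\mathcal P(\w)$, so that $\Wall\A=\beta\w$. Let $Z=Z_n=\mathcal P(\w)$ be the Cantor set with the basic neighborhoods $B_k(z)=\{z'\subset\w:z'\cap k=z\cap k\}$, and let $e$ be the identity map. Endow the set
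$$E=\beta\w\times\mathcal P(\w)^{<\w}$$
with the topology defined by (U1) and (U2).

\begin{example}\label{ex:main}
The space $E$ has the following properties:
\begin{itemize}
\item[1)] $E$ is a first-countable $T_1$-space of cardinality $2^\cc$ with $2^\cc$ isolated points;
\item[2)] the product of $E$ with any Lindel\"of space is Lindel\"of, and so all finite powers of $E$ are Lindel\"of.
\end{itemize}
\end{example}

\begin{proof}
The first statement follows from Proposition~\ref{p:T1} and the equality $|\beta\w|=2^\cc$, see \cite[\S3.6]{Eng}. The second follows from Propositions~\ref{p:lay} and \ref{p:L}.
\end{proof}

\begin{remark}
The space $E$ is a countable union of sets, each of which is covered by finitely many members of any open cover of $E$. By Gryzlov's theorem, $E$ is nevertheless not $\sigma$-compact, and by Arhangel'skii's theorem it is not Hausdorff.
\end{remark}

\begin{remark}
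A counterexample can also be made separable. Add to $E$ a sequence of new isolated points $d_n$, $n\in\w$, and replace each basic neighborhood $U_k(p,s)$ by $U_k(p,s)\cup\{d_n:n\ge k\}$. Since the number $m$ in Lemma~\ref{l:open} can be taken $\ge k$, this defines a first-countable $T_1$-topology. The resulting space is the union of its Lindel\"of subspace $E$ and the countable dense set $\{d_n\}_{n\in\w}$.
\end{remark}

Next we show that the implication $(4)\Ra(3)$ in Theorem~\ref{t:emb} fails, even for normal locally compact spaces.

\begin{example}
The ordinal $\w_1$ with the order topology does not embed into any first-countable Lindel\"of $T_1$-space.
\end{example}

\begin{proof}
Suppose that $\w_1$ is a subspace of such a space $X$. Any countably many closed unbounded subsets of $\w_1$ have a common point. By the Lindel\"of property, some $x\in X$ lies in the closure of every closed unbounded subset of $\w_1$. If $U$ is an open neighborhood of $x$, then $\w_1\setminus U$ is closed in $\w_1$ and does not have $x$ in its closure, so it is bounded. Intersecting a countable base at $x$, we conclude that $\w_1\setminus\{x\}$ is bounded in $\w_1$, which is absurd.
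\end{proof}

Theorem~\ref{t:main} and Proposition~\ref{p:meas} leave undecided the range between the first inaccessible and the first measurable cardinal.

\begin{question}
Let $\kappa$ be an inaccessible cardinal below the first measurable cardinal. Is there a first-countable Lindel\"of $T_1$-space of cardinality at least $\kappa$?
\end{question}

\end{document}
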